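\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\G}{{\rm G}}
\newcommand{\rk}{\operatorname{rank}}

\begin{document}

\title{Mordell--Weil ranks and class field towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given an elliptic curve $E$ over $\Q$, we construct a cyclotomic field $K$ such that $E$ has infinite rank over the Hilbert class field tower of $K$. For any $\varepsilon>0$, one can arrange that $E(L)$ has rank at least $[L:K]^{1/3-\varepsilon}$ for extensions $L/K$ of arbitrarily large degree inside the tower. The same holds, with $K$ a suitable number field, for every abelian variety which shares an isogeny factor with the Jacobian of a Shimura curve, and in particular for every abelian variety with complex multiplication. The points come from Shimura curves over totally real fields of growing degree. We show that they have infinite order by prescribing their ramification at one prime.
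\end{abstract}

\maketitle

\section{Introduction}

By the {\it Mordell--Weil theorem}, the points of an abelian variety over a number field form a finitely generated group. A classical problem, going back to Mazur \cite{Maz72} and to Frey and Jarden \cite{FJ74}, is to decide over which infinite algebraic extensions the rank remains finite. For example, an elliptic curve over $\Q$ has finite rank over each cyclotomic $\Z_p$-extension of $\Q$ \cite{Roh84} \cite{Kat04}, and infinite rank over the compositum of all quadratic fields \cite{FJ74}. Infinite rank also occurs over some $p$-adic Lie extensions \cite{Har79}, among them anticyclotomic ones \cite{Cor02} \cite{Vat03}. In all these examples of growth, the new points are paid for by new ramification: either infinitely many primes ramify, or one prime ramifies more and more deeply. In this paper no ramification is allowed at all.

Given a number field $K$, denote by $K^{\rm cft}$ its {\it Hilbert class field tower}, that is, the union of its iterated Hilbert class fields. Golod and Shafarevich \cite{GS64} showed that $K^{\rm cft}/K$ may be infinite. The question we consider is whether an abelian variety over $K$ can then have infinite rank over $K^{\rm cft}$.

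Our main result, in \S3.1, shows that it can, and that every elliptic curve over $\Q$ provides examples.

\vspace{3mm}

\noindent
{\bf Theorem 1} (corollaries \ref{overQ} and \ref{others}). {\it Let $\varepsilon>0$ and let $A$ be one of the following:

\noindent
- an elliptic curve over $\Q$,

\noindent
- an elliptic curve with non integral $j$-invariant over a totally real field,

\noindent
- a non-zero abelian variety with complex multiplication over a number field.

\noindent
Then there is a number field $K$, over which $A$ is defined, with these two properties:

\noindent
{\rm (1)} $A(K^{\rm cft})$ has infinite rank,

\noindent
{\rm (2)} $\rk A(L) \geq [L:K]^{1/3-\varepsilon}$ for finite subextensions $L/K$ of $K^{\rm cft}/K$ of arbitrarily large degree.

\noindent
In the first case, $K$ may be taken to be a cyclotomic field.}

\vspace{3mm}

The only property of $A$ that we use is that it receives a non-zero homomorphism from the Jacobian of a Shimura curve (theorem \ref{main} and corollary \ref{geometric}). The exponent in part (2) cannot be replaced by any number larger than $1$ (proposition \ref{upper}).

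The closest earlier results that we know of are those of Murty and Ouyang \cite{MO06} and of Lim and Murty \cite{LM15}, who study the growth of Selmer groups along $p$-class field towers in the complex multiplication case. Such growth could be due to the Tate--Shafarevich group, and so does not yield points. To our knowledge, no abelian variety was known to have infinite rank over an everywhere unramified extension of a number field.

Our points are images of CM points. In the work of Cornut and Vatsal \cite{CV07}, the totally real base field is fixed and the conductor of the points tends to infinity. We do the opposite: the conductor divides a fixed integer and the base field $F$ runs through a tower with bounded root discriminant. The resulting ramification has bounded depth, as in \cite{HM02}, and a single number field $K$ absorbs it.

The difficulty is to prove that the points have infinite order while the Shimura curve varies with $F$. On a fixed curve, it suffices to compare the size of a Galois orbit with the degree of the modular parametrization \cite{NS99}, but we have no usable bound for this degree. In \S2.3 we give a criterion in which the degree is replaced by the {\it genus}. It combines Mazur's formal immersion method \cite{Maz78} with the fact that canonical lifts are determined by their reductions; the latter was applied to relations among CM points by Buium and Poonen \cite{BP09}. The genus and the number of available CM points both grow exponentially with $[F:\Q]$, and a large enough conductor makes the second rate exceed the first one. Comparisons of this kind, along towers with completely split primes, are familiar from Lenstra's codes \cite{Len86} and from the recent disproof of the unit distance conjecture (see \cite{Alo26}).

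The method has three limitations. The field $K$ depends on $A$. We use the full class field tower, and not the $p$-class field tower for a single prime $p$. Finally, we prove nothing about abelian varieties unrelated to Shimura curves.

\section{First statements on ramified CM points}

In \S2.1 we fix the notation and state the known results on Shimura curves that we need. Two lemmas on reduction modulo a prime are proved in \S2.2. They are combined in \S2.3 into a criterion for a point to have infinite order.

All number fields are subfields of $\Qb\subset\C$. For such a field $k$, we write $O_k$ for its ring of integers, $d_k$ for its discriminant and $\G_k$ for its absolute Galois group. Its {\it root discriminant} is $|d_k|^{1/[k:\Q]}$. A hat denotes the tensor product with $\widehat{\Z}$.

\subsection{Basics on Shimura curves}
General references are \cite{Car86a} and \cite[chapter 3]{YZZ13}. Let $F$ be a totally real field of degree $d$. Let $B$ be a quaternion algebra over $F$ which is split at the real place $F\subset\mathbb{R}$ and ramified at the other real places.

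\subsubsection{Curves and Jacobians}
Each compact open subgroup $U\subset\widehat{B}^\times$ defines a smooth projective connected curve $X_U$ over $F$ with
$$X_U(\C)=B^\times\backslash(\C\smallsetminus\mathbb{R})\times\widehat{B}^\times/U$$
(cusps are to be added if $B={\rm M}_2(\Q)$). The class of $(z,b)$ is written $[z,b]$. If $g^{-1}U'g\subset U$, then $[z,b]\mapsto[z,bg]$ is a morphism $T_g:X_{U'}\to X_U$ over $F$.

The curve $X_U$ need not be geometrically connected. Its Jacobian $J_U$ is the abelian variety over $F$ which parametrizes the divisor classes of degree $0$ on each geometric component. By strong approximation, the points $[z,b]$ with ${\rm Im}(z)>0$ and $b$ of reduced norm $1$ all lie on one geometric component. We denote it by $C_U$ and its genus by $g_U$.

\subsubsection{The genus}
Assume that $F\neq\Q$. Let $\OO$ be a maximal order of $B$ and $\OO^1$ its group of elements of reduced norm $1$. By Shimizu's formula \cite[chapter 39]{Voi21}, the quotient of the upper half-plane by $\OO^1$ has area
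$$2\pi\cdot\frac{4\,\zeta_F(2)}{(2\pi)^{2d}}\,|d_F|^{3/2}\prod_{\mathfrak p}({\rm N}\mathfrak p-1),$$
where $\mathfrak p$ runs over the finite primes ramified in $B$. The fraction is at most $4\cdot 24^{-d}<1$. If $U\subset\widehat{\OO}^\times$, then $C_U$ is covered by the quotient of the upper half-plane by $\OO^1\cap U$. Hence the Gauss--Bonnet formula gives
\begin{equation}\label{genus}
2g_U-2\;\leq\;[\widehat{\OO}^\times:U]\;|d_F|^{3/2}\prod_{\mathfrak p}{\rm N}\mathfrak p .
\end{equation}

\subsubsection{Automorphic description}
Let $\Pi(B)$ be the set of cuspidal automorphic representations $\pi$ of $\GL_2$ over $F$ which are holomorphic of parallel weight $2$ and belong to the discrete series at each finite prime ramified in $B$. Let $\pi^B$ be the finite part of the Jacquet--Langlands transfer of $\pi$ to $B$ \cite{JL70}. Fix a prime number $\lambda$ and an isomorphism $\Qb_\lambda\simeq\C$. We use the following two facts (\cite[\S2]{Car86b}, \cite[\S3.2]{YZZ13}).

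\vspace{1mm}

\noindent
(A1) The space $\mathcal S=\varinjlim_U H^0(X_U(\C),\Omega^1)$, on which $g\in\widehat B^\times$ acts by $T_g^*$, is the direct sum of the $\pi^B$, $\pi\in\Pi(B)$. The local components of a cuspidal $\pi$ have infinite dimension. So, if $B$ is split at a finite prime $v$, no non-zero element of $\mathcal S$ is fixed by $\SL_2(F_v)$.

\vspace{1mm}

\noindent
(A2) The $\G_F$-module $H^1(X_{U,\Qb},\Qb_\lambda)$ is a direct sum of two-dimensional representations $\rho_\pi$, $\pi\in\Pi(B)$, each taken $\dim(\pi^B)^U$ times. At almost all primes, the Frobenius eigenvalues of $\rho_\pi$ are the Satake parameters of $\pi$, in a normalization which is the same for all $F$ and $B$.

\vspace{1mm}

We also use Faltings' theorem \cite{Fal83} in this form: there is a non-zero homomorphism between two abelian varieties over a number field $k$ if and only if their groups $H^1(-,\Qb_\lambda)$ have a common irreducible constituent as $\G_k$-modules.

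\subsubsection{CM points}
Let $M$ be a totally imaginary quadratic extension of $F$ in which no prime ramified in $B$ splits. Fix an embedding $M\subset B$ and a maximal order $\OO$ of $B$ containing $O_M$. From now on, $z$ is the fixed point of $M^\times$ in the upper half-plane. The points $[z,b]$ are the {\it CM points} of $X_U$. One has $[z,b]=[z,b']$ if and only if $b'\in M^\times bU$.

By Shimura's reciprocity law, these points are defined over the maximal abelian extension of $M$. If the embedding and the Artin map $t\mapsto\sigma_t$ are suitably normalized, then
\begin{equation}\label{rec}
\sigma_t[z,b]=[z,tb]\qquad(t\in\widehat M^\times).
\end{equation}

For a prime $v$ of $F$ which splits in $M$, we identify $\OO_v$ with ${\rm M}_2(O_{F,v})$ in such a way that $M_v$ consists of the diagonal matrices. Set
$$\delta_v(a,a')=\begin{pmatrix}a&0\\0&a'\end{pmatrix},\qquad n_v(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},$$
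and view these matrices in $\widehat B^\times$, with component $1$ at the other primes. Multiplying out $n_v(-x')\,\delta_v(a,a')\,n_v(x)$ shows that
\begin{equation}\label{matrix}
\delta_v(a,a')\,n_v(x)\in n_v(x')\,\OO_v^\times
\iff
\begin{cases} a,\,a'\in O_{F,v}^\times,\\ ax-a'x'\in O_{F,v}.\end{cases}
\end{equation}
If $\mu\in M^\times$ has component $\delta_v(a,a')$ at $v$, then $a/a'$ is the image of $\mu/\overline{\mu}$ under the embedding $M\to F_v$ given by the first diagonal entry.

\subsubsection{Reduction}
Assume that $F\neq\Q$ and $U=\prod_vU_v$. Let $\fl$ be a prime of $F$ which splits in $M$ and satisfies $U_\fl=\OO_\fl^\times$.

\vspace{2mm}

\noindent
{\bf Ordinary Reduction Theorem.} {\it {\rm (1)} The curve $X_U$ has a smooth proper model over $O_{F,\fl}$.

\noindent
{\rm (2)} Let $w$ be a place of $\Qb$ above $\fl$. Two CM points $[z,b]$ and $[z,b']$ have the same reduction at $w$ if and only if $b'\in M^\times\mathsf N\,b\,U$. Here $\mathsf N\subset\GL_2(F_\fl)$ is the group of upper or of lower unipotent matrices, depending on the prime of $M$ below $w$.}

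\vspace{2mm}

Part (1) is in \cite{Car86a}. For part (2), see \cite[\S5]{Zha01} and \cite[\S8.4]{YZZ13}. These references take $U$ small enough away from $\fl$. The general case follows on dividing by a finite group: the quotient of a smooth relative curve over $O_{F,\fl}$ is smooth, and its geometric points are the orbits.

By the Iwasawa decomposition, the double cosets $\mathsf N\backslash\GL_2(F_\fl)/U_\fl$ are in bijection with $M_\fl^\times/O_{M,\fl}^\times$. So, for $t\in M_\fl^\times$ and any $\gamma\in\GL_2(F_\fl)$,
\begin{equation}\label{iwasawa}
t\gamma\in\mathsf N\,\gamma\,U_\fl\iff t\in O_{M,\fl}^\times .
\end{equation}

\subsection{Conditions for a divisor class to have infinite order}
In this subsection, $\ell$ is an odd prime number. The first lemma is a form of the formal immersion argument of \cite{Maz78}.

\begin{lemma}\label{immersion}
Let $X$ be a smooth projective connected curve over a number field $F$, with a smooth proper model at a prime $\fl$ such that $F_\fl=\Q_\ell$. Let $q$ be a surjective homomorphism over $F$, with connected kernel, from the Jacobian of $X$ to an abelian variety $A'\neq0$. Let $C$ be a geometric component of $X$, of genus $g$.

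Then there are a place $w$ of $\Qb$ above $\fl$ and a set $Z$ of at most $2g-2$ points of the reduction of $C$ at $w$ with the following property. If two distinct points $y,y'\in C(\Qb)$ have the same reduction, and if this reduction is not in $Z$, then $q(y-y')$ is non-zero and reduces to zero at $w$.
\end{lemma}

\begin{proof}
Let $W$ be the ring of Witt vectors of $\overline{\mathbb F}_\ell$. Over $W$, the model of $X$ is a disjoint union of smooth proper curves $\mathcal C_i$ with geometrically connected fibers. The map $q$ extends to a homomorphism of abelian schemes $\prod_i{\rm Jac}(\mathcal C_i)\to\mathcal A'$.

Over a discrete valuation ring of absolute ramification index $<\ell-1$, a short exact sequence of abelian varieties with good reduction extends to a short exact sequence of abelian schemes \cite[\S7.5, theorem 4]{BLR90}. Hence our homomorphism is smooth. A non-zero invariant differential on the special fiber of $\mathcal A'$ thus has a non-zero pull-back to the special fiber of ${\rm Jac}(\mathcal C_i)$ for some $i$. As $\G_F$ permutes the geometric components of $X$ transitively, there is an embedding $\Qb\to\Qb_\ell$ above $\fl$ under which $C$ corresponds to $\mathcal C_i$. Let $w$ be the associated place.

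Map $\mathcal C_i$ to its Jacobian by means of a $W$-point, and let $\psi:\mathcal C_i\to\mathcal A'$ be the composite with $q$. The pull-back by $\psi$ of our differential is a non-zero regular differential on the special fiber of $\mathcal C_i$. Let $Z$ be its set of zeros. At a closed point outside $Z$, the morphism $\psi$ is surjective on cotangent spaces, hence on completed local rings. It is therefore injective on the points which reduce to that closed point. So $q(y-y')=\psi(y)-\psi(y')$ is non-zero, and it clearly reduces to zero.
\end{proof}

The point provided by lemma \ref{immersion} could still be a torsion point of $\ell$-power order. The next lemma rules this out when its field of definition is unramified at a second prime above $\ell$.

\begin{lemma}\label{torsion}
Let $A$ be an abelian variety over a number field $M_0$. Let $M/M_0$ be a finite extension, linearly disjoint from $M_0(A[\ell])/M_0$, such that $\ell$ is unramified in $M/\Q$. Let $A'$ be an abelian variety over $M$ having a homomorphism to $A_M$ with finite kernel. Let $H/M$ be a finite Galois extension and $w$ a place of $\Qb$ above $\ell$ at which $A'$ has good reduction. Assume that

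\noindent
{\rm (a)} the ramification index of $H/M$ at $w$ is prime to $\ell$,

\noindent
{\rm (b)} $H/M$ is unramified at some place $w_*$ of $\Qb$ which has the same restriction to $M_0$ as $w$.

\noindent
Then no non-zero torsion point of $A'(H)$ reduces to zero at $w$.
\end{lemma}

\begin{proof}
Such a point would have $\ell$-power order, and so would have a multiple $Q$ of order $\ell$. Consider the $\G_M$-module $V=A'(H)[\ell]$.

As $A'$ is isogenous to an abelian subvariety of $A_M$, each composition factor of $V$ is a composition factor of the $\G_M$-module $A[\ell]$. The groups $\G_M$ and $\G_{M_0}$ have the same image in ${\rm Aut}(A[\ell])$. Hence each of these factors is the restriction of a $\G_{M_0}$-module.

The inertia groups $I_w$ and $I_{w_*}$ of $\G_{M_0}$ are conjugate in $\G_{M_0}$, and both lie in $\G_M$. By (b), $I_{w_*}$ acts trivially on each composition factor of $V$. Then so does $I_w$, which therefore acts on $V$ through an $\ell$-group. By (a), this action is trivial. Thus $Q$ is defined over an unramified extension of $\Q_\ell$. But $\ell$ is odd, so the kernel of reduction is torsion free over such a field. This is a contradiction.
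\end{proof}

\subsection{A non torsion criterion at one prime}
Take $F\neq\Q$, $B$, $M$, $\OO$ and $U=\prod_vU_v$ as in \S2.1. Suppose that $M=M_0F$, where $M_0$ is a totally imaginary quadratic extension of a subfield $F_0$ of $F$. Let $A$ be an abelian variety over $F_0$ and $\ell$ an odd prime number. Assume the following:

\vspace{1mm}

\noindent
(H1) $\ell$ splits completely in $M/\Q$, and $M/M_0$ is linearly disjoint from $M_0(A[\ell])/M_0$,

\noindent
(H2) $\fl$ and $\fl_*$ are distinct primes of $F$ which divide $\ell$ and lie above the same prime of $F_0$, and $U_v=\OO_v^\times$ for $v\in\{\fl,\fl_*\}$.

\vspace{1mm}

\noindent
Let $\mathcal B$ be a set of elements of $\widehat B^\times$ which have reduced norm $1$ and have component $1$ at $\fl$ and at $\fl_*$. For $b\in\mathcal B$, consider the two points
$$y^+(b)=[z,n_\fl(1/\ell)\,b],\qquad y^-(b)=[z,n_\fl(-1/\ell)\,b]$$
of $C_U$. By \eqref{rec} and \eqref{matrix}, they are exchanged by the inertia element $\sigma_t$ with $t=\delta_\fl(-1,1)$.

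\begin{proposition}\label{criterion}
Assume that $y^+(b)\neq y^-(b)$ for every $b\in\mathcal B$, and that there are more than $2g_U-2$ distinct points among the $[z,b]$, $b\in\mathcal B$. Then, for every non-zero homomorphism $f:J_U\to A_F$ over $F$, there is some $b\in\mathcal B$ such that $f(y^+(b)-y^-(b))$ has infinite order.
\end{proposition}

\begin{proof}
Let $q:J_U\to A'$ be the quotient of $J_U$ by the identity component of the kernel of $f$. Then $A'\neq0$, and $f$ is the composite of $q$ with a homomorphism $A'\to A_F$ with finite kernel. Lemma \ref{immersion}, applied to $q$ and $C_U$, provides a place $w$ and a set $Z$.

By \eqref{iwasawa} and the Ordinary Reduction Theorem, $y^+(b)$ and $y^-(b)$ have the same reduction at $w$. Suppose next that $y^+(b)$ and $y^+(b')$ have the same reduction. Then
$$n_\fl(1/\ell)\,b'\in\mu\,\mathsf N\,n_\fl(1/\ell)\,b\,U$$
for some $\mu\in M^\times$. By \eqref{iwasawa}, the component of $\mu$ at $\fl$ is a unit, and so lies in $U_\fl$. Together with the other components of the relation, this gives $b'\in\mu bU$, that is, $[z,b]=[z,b']$. Hence the points $y^+(b)$ have more than $2g_U-2$ distinct reductions. Choose $b$ such that the reduction of $y^+(b)$ is not in $Z$. The point $Q=q(y^+(b)-y^-(b))$ is then non-zero and reduces to zero at $w$.

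Let $H$ be the field of definition of $y^+(b)$ over $M$. It is abelian over $M$, so $y^-(b)$ and $Q$ are defined over $H$ too. By \eqref{rec} and \eqref{matrix}, $\sigma_t$ fixes $y^+(b)$ if $t\in O_{M,\fl_*}^\times$ or if $t\in 1+\ell O_{M,\fl}$. So $H/M$ is unramified above $\fl_*$, and its ramification index at $w$ divides $\ell-1$. As $M=M_0\otimes_{F_0}F$, condition (H2) provides a place $w_*$ above $\fl_*$ with the same restriction to $M_0$ as $w$. By lemma \ref{torsion}, $Q$ has infinite order. Hence so does its image in $A$.
\end{proof}

\section{Unramified extensions with large rank}

Our general result is stated in \S3.1. We deduce theorem 1 from it in \S3.2 and compare it with an upper bound in \S3.3. Its proof occupies \S3.4.

\subsection{Abelian varieties parametrized by Shimura curves}

\subsubsection{General result}
Let $F_0$ be a totally real field and $B_0$ a quaternion algebra over $F_0$ as in \S2.1. Let $J$ be the Jacobian of one of the associated Shimura curves.

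\begin{theorem}\label{main}
Let $A$ be an abelian variety over $F_0$ which receives a non-zero homomorphism from $J$ over $F_0$, and let $0<\varepsilon<1/3$. Then there is a finite extension $K/F_0$ such that
$$\rk A(L)\geq[L:K]^{1/3-\varepsilon}$$
for finite subextensions $L/K$ of $K^{\rm cft}/K$ of arbitrarily large degree. In particular, $A(K^{\rm cft})$ has infinite rank.
\end{theorem}

\noindent
{\it Addendum} \ref{main}. If $F_0=\Q$ and $B_0={\rm M}_2(\Q)$, then $K$ may be taken to be a cyclotomic field.

\vspace{2mm}

Both statements are proved in \S3.4.

\subsubsection{Geometric form}
The field of definition of the parametrization plays no role in the conclusion.

\begin{corollary}\label{geometric}
Let $A$ be an abelian variety over a number field which receives a non-zero homomorphism from $J$ over $\Qb$, and let $0<\varepsilon<1/3$. Then the conclusion of theorem \ref{main} holds for some number field $K$ over which $A$ is defined.
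\end{corollary}

\begin{proof}
Some $F_0$-simple quotient $A_0$ of $J$ has, over $\Qb$, a simple isogeny factor $A_1$ in common with $A$. The group $\G_{F_0}$ permutes the isotypic components of $A_{0,\Qb}$ transitively. So $A_{0,\Qb}$ is isogenous to a product of at most $\dim A_0$ conjugates $A_1^\sigma$, $\sigma\in\G_{F_0}$.

Apply theorem \ref{main} to $A_0$ and $\varepsilon/2$, and call the resulting fields $K_0$ and $L_0$. Let $K\supset K_0$ be a finite Galois extension of $F_0$ over which all these varieties and isogenies are defined. For each $L_0$, there is some $\sigma$ such that
$$\rk A_1^\sigma(L_0K)\geq[L_0:K_0]^{1/3-\varepsilon/2}/\dim A_0 .$$
The same lower bound then holds for $A(L)$, where $L=\sigma^{-1}(L_0K)$. One has $L\subset K^{\rm cft}$ and $[L:K]\leq[L_0:K_0]\leq[L:K]\,[K:K_0]$. It remains to let $[L_0:K_0]$ tend to infinity.
\end{proof}

\subsection{Examples}

\subsubsection{Elliptic curves over $\Q$}
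Every elliptic curve over $\Q$ is a quotient of the Jacobian of a modular curve \cite{BCDT01}. Theorem \ref{main} and its addendum thus give the following.

\begin{corollary}\label{overQ}
Let $E$ be an elliptic curve over $\Q$ and $0<\varepsilon<1/3$. There is a cyclotomic field $K$ such that $\rk E(L)\geq[L:K]^{1/3-\varepsilon}$ for finite subextensions $L/K$ of $K^{\rm cft}/K$ of arbitrarily large degree.
\end{corollary}

\subsubsection{Totally real fields and complex multiplication}

\begin{corollary}\label{others}
The conclusion of corollary \ref{geometric} holds in these two cases:

\noindent
{\rm (1)} $A$ is an elliptic curve over a totally real field and its $j$-invariant is not an algebraic integer,

\noindent
{\rm (2)} $A$ is a non-zero abelian variety over a number field with complex multiplication over $\Qb$.
\end{corollary}

\begin{proof}
It suffices to find a totally real field $F_0$ and a cuspidal representation $\pi$ over $F_0$, of parallel weight $2$, with two properties: $\pi$ is in the discrete series at some finite prime $v$, and $\rho_\pi$ has a constituent in common with $H^1(A_{\Qb},\Qb_\lambda)$ on an open subgroup of $\G_{F_0}$. Indeed, according to the parity of $[F_0:\Q]$, one can choose $B_0$ to be ramified either at no finite prime or at $v$ only. Then $\pi\in\Pi(B_0)$, and corollary \ref{geometric} applies by (A2) and Faltings' theorem.

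(1) The curve $A$ becomes modular over some totally real field $F_0$ \cite[appendix]{Nek09}. By local--global compatibility, the associated representation is special at any prime where the $j$-invariant is not integral.

(2) Over a large enough number field, $H^1(A_{\Qb},\Qb_\lambda)$ is a sum of algebraic Hecke characters \cite[\S7]{ST68}. Pick one of them. Its infinity type is induced from a CM type of a CM field $M^*$. Let $F_0$ be the maximal totally real subfield of $M^*$, and let $\psi$ be an algebraic Hecke character of $M^*$ whose infinity type is this CM type. The two $\lambda$-adic characters then agree on an open subgroup. Let $v$ be a prime of $F_0$ which is inert in $M^*$. After twisting $\psi$ by a character of finite order, we may assume that $\psi_v$ differs from its conjugate over $F_{0,v}$. The automorphic induction of $\psi$ to $F_0$ \cite[\S12]{JL70} is then cuspidal of parallel weight $2$, and supercuspidal at $v$.
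\end{proof}

\subsection{An upper bound}
Let $k$ be a number field of degree $n$ and root discriminant $\Delta$. Each ideal class contains an integral ideal of norm at most $|d_k|^{1/2}$. The number of such ideals is at most $|d_k|\,\zeta_k(2)$. So the class number satisfies
\begin{equation}\label{classnumber}
h(k)\leq(2\Delta)^n .
\end{equation}

\begin{proposition}\label{upper}
Let $A$ be an abelian variety over a number field $K$. There is a constant $c$ such that $\rk A(L)\leq c\,[L:K]$ for every finite unramified extension $L/K$.
\end{proposition}

\begin{proof}
We may replace $K$ by $K(A[2])$. Let $S$ be the set of places of $L$ which are archimedean, divide $2$ or are bad for $A$. The usual descent embeds $A(L)/2A(L)$ in a product of $2\dim A$ copies of the group of square classes of $L^\times$ with even valuation outside $S$. This group has dimension at most $|S|+\log_2h(L)$ over $\mathbb F_2$. As $L$ and $K$ have the same root discriminant, \eqref{classnumber} gives the result.
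\end{proof}

\subsection{Proof of theorem \ref{main}}
We construct a tower of totally real fields in \S3.4.1 and parametrize $A$ over each of its layers in \S3.4.2. A point of $A$ is defined in \S3.4.3. We show in \S3.4.4--5 that its conjugates generate a group of large rank, and we remove the ramification in \S3.4.6.

\subsubsection{The tower}
We make the following choices, in this order.

\vspace{1mm}

\noindent
(a) An integer $N\geq1$, divisible by each finite prime ramified in $B_0$, such that the level subgroup defining $J$ contains the principal congruence subgroup of level $N$ of a maximal order of $B_0$.

\noindent
(b) A totally imaginary quadratic extension $M_0/F_0$ in which no prime ramified in $B_0$ splits. In the situation of the addendum, this condition is empty, and we choose $M_0$ so that all prime divisors of $N$ split in it.

\noindent
(c) Two distinct odd primes $\ell$ and $r$ which do not divide $N$ and split completely in $M_0/\Q$.

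\noindent
(d) An odd prime $p$ which does not divide $[M_0(A[\ell]):M_0]$.

\vspace{1mm}

\noindent
Let $S$ be the set of prime divisors of $N\ell r$.

\begin{lemma}\label{tower}
There are a cyclic extension $k_0/\Q$ of degree $p$ and Galois $p$-extensions $k/\Q$ of arbitrarily large degree such that $k$ is an unramified extension of $k_0$ and each prime of $S$ splits completely in $k$.
\end{lemma}

\begin{proof}
Pick an integer $m\geq3+2\sqrt{p+p|S|}$. Pick distinct primes $q_1,\dots,q_m\notin S$ which split completely in the splitting field of $\prod_{a\in S}(T^p-a)$. Each prime of $S$ then splits completely in the subfield of degree $p$ of $\Q(\mu_{q_i})$. Let $k_1$ be the compositum of these $m$ subfields. Its Galois group is $(\Z/p\Z)^m$. Let $k_0$ be the fixed field of the kernel of the sum of the coordinates. Every $q_i$ ramifies in $k_0$, so $k_1/k_0$ is unramified.

Let $k_\infty$ be the maximal unramified pro-$p$ extension of $k_0$ in which the $p|S|$ primes above $S$ split completely. It contains $k_1$, so its Galois group over $k_0$ needs at least $m-1$ generators. For a totally real field of degree $n$, a set of $n'$ primes to be split and $p$ odd, the Golod--Shafarevich theorem says that such a group is infinite once it needs at least $2+2\sqrt{n+n'}$ generators \cite[chapter X, \S10]{NSW08}. Hence $k_\infty/\Q$ is an infinite Galois pro-$p$ extension. We take for $k$ its finite Galois subextensions containing $k_0$.
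\end{proof}

Let $\Delta$ be the root discriminant of $M_0k_0$. Fix an integer $s_0\geq1$ with
\begin{equation}\label{s0}
r^{s_0-1}>\ell\,N^5\Delta^{3/2}.
\end{equation}
Then fix an integer $j\geq1$, large enough that, with $s=3j+s_0$,
\begin{equation}\label{j}
r^{j-1}\geq\bigl(8\,\Delta^2N^2\ell^2\,r^{s}\bigr)^{1/3-\varepsilon}.
\end{equation}
None of these choices depends on the field $k$ of lemma \ref{tower}.

Now take any such $k$ which is not contained in $F_0$, and set
$$F=F_0k,\qquad M=M_0k,\qquad d=[F:\Q].$$
The field $F$ is totally real, as $k/\Q$ is Galois of odd degree. The root discriminant of $M$ is $\Delta$, and that of $F$ is at most $\Delta$. The extensions $F/F_0$ and $M/M_0$ are Galois $p$-extensions in which all primes above $S$ split completely. By (c) and (d), condition (H1) of \S2.3 holds. As $F\neq F_0$, we can fix two distinct primes $\fl$ and $\fl_*$ of $F$ above one and the same prime of $F_0$ dividing $\ell$.

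\subsubsection{The parametrization over $F$}
Let $\Sigma_0$ be the set of finite primes ramified in $B_0$, and $\Sigma$ the set of primes of $F$ above them. As $[F:F_0]$ is odd and $\Sigma_0$ splits completely in $F$,
$$|\Sigma|+d-1\equiv|\Sigma_0|+[F_0:\Q]-1\equiv0\pmod 2 .$$
So there is a quaternion algebra $B$ over $F$ as in \S2.1 whose set of finite ramified primes is $\Sigma$. No prime of $\Sigma$ splits in $M$. Choose $M\subset B$, $\OO$ and $z$ as in \S2.1.4, and let $U\subset\widehat\OO^\times$ be the principal congruence subgroup of level $N$.

\begin{lemma}\label{param}
There is a non-zero homomorphism $f:J_U\to A_F$ over $F$.
\end{lemma}

\begin{proof}
By (A2), there is some $\pi_0\in\Pi(B_0)$ such that $\rho_{\pi_0}$ has a constituent in common with $H^1(A_{\Qb},\Qb_\lambda)$ and $\pi_0^{B_0}$ has a non-zero vector of principal level $N$. The extension $F/F_0$ is a succession of cyclic extensions of odd prime degree. So $\pi_0$ has a base change $\pi$ to $F$, which is cuspidal and is compatible with local base change \cite{Lan80}.

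The primes dividing $N$ and the real places split completely in $F/F_0$. At these places, the components of $\pi$ are those of $\pi_0$. At the other places, $\pi$ is unramified. Hence $\pi\in\Pi(B)$. As maximal orders are locally conjugate, we also get $(\pi^B)^U\neq0$.

By the Tchebotarev density theorem, $\rho_\pi$ and the restriction of $\rho_{\pi_0}$ to $\G_F$ have the same constituents. The lemma follows from (A2) and Faltings' theorem.
\end{proof}

\subsubsection{The point and its field of definition}
Set $R=O_F\otimes\Z_r\simeq\Z_r^d$. We use $\delta_r(a,a')$ and $n_r(x)$, with entries in $R[1/r]$, for the products of the matrices of \S2.1.4 over the $d$ primes above $r$. Consider the two points
$$x^\pm=[z,\,n_\fl(\pm1/\ell)\,n_r(r^{-s})]$$
of $C_U$, and set $P=f(x^+-x^-)$.

Let $\mathcal U$ be the group of all $t\in\widehat O_M^\times$ such that $t\equiv1$ mod $N\ell$ and whose component $\delta_r(a,a')$ above $r$ satisfies $a\equiv a'$ mod $r^s$. Let $H$ be the abelian extension of $M$ attached to $M^\times\mathcal U$ by class field theory. Its conductor divides $N\ell r^s$. By \eqref{rec} and \eqref{matrix}, the points $x^\pm$ are defined over $H$. So $P\in A(H)$. By \eqref{classnumber},
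\begin{equation}\label{degree}
[H:\Q]\leq2d\cdot h(M)\cdot(N\ell)^{2d}\,r^{sd}\leq\bigl(8\,\Delta^2N^2\ell^2\,r^s\bigr)^d .
\end{equation}

Set $\Gamma=R/r^jR\simeq(\Z/r^j\Z)^d$. As $s\geq2j$, the map $\beta\mapsto1+r^{s-j}\beta$ is a homomorphism from $\Gamma$ to $(R/r^sR)^\times$. Hence $\Gamma$ acts on $A(H)$, with $\beta$ acting as $\sigma_t$ for $t=\delta_r(1+r^{s-j}\beta,1)$. By \eqref{rec} and \eqref{matrix},
\begin{equation}\label{shift}
\sigma_t\,x^\pm=[z,\,n_\fl(\pm1/\ell)\,n_r(r^{-s})\,n_r(r^{-j}\beta)].
\end{equation}

Call a character $\chi:\Gamma\to\C^\times$ {\it primitive} if it is injective on each of the $d$ factors $\Z/r^j\Z$. There are $(r^j-r^{j-1})^d$ primitive characters. Our aim is to show that all of them occur in $A(H)\otimes\C$.

\subsubsection{Twists of the parametrization}
Fix a primitive character $\chi$. Let $e\in\Q[\Gamma]$ be the sum of the idempotents of the Galois conjugates of $\chi$. Write $|\Gamma|\,e=\sum_\beta c_\beta[\beta]$ with $c_\beta\in\Z$, where $\beta$ runs over representatives of $\Gamma$ in $R$.

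Let $U'$ be the subgroup of $U$ which agrees with $U$ away from $r$ and whose component above $r$ is
$$\left\{\begin{pmatrix}a_1&a_2\\a_3&a_4\end{pmatrix}\in\GL_2(R)\;:\;a_3\equiv0\bmod r^{2j},\;\;a_1\equiv a_4\bmod r^j\right\}.$$
Its index in $U$ is $\bigl((r+1)r^{2j-1}\cdot(r-1)r^{j-1}\bigr)^d\leq r^{3jd}$. As $[\widehat\OO^\times:U]\leq N^{4d}$, the bound \eqref{genus} gives
\begin{equation}\label{genus2}
2g_{U'}-2\leq\bigl(N^5\Delta^{3/2}\,r^{3j}\bigr)^d .
\end{equation}
The identity
$$n_r(-x)\begin{pmatrix}a_1&a_2\\a_3&a_4\end{pmatrix}n_r(x)=\begin{pmatrix}a_1-xa_3&a_2+x(a_1-a_4)-x^2a_3\\a_3&a_4+xa_3\end{pmatrix}$$
shows that $n_r(x)^{-1}U'n_r(x)\subset U$ for $x\in r^{-j}R$. So right multiplication by $n_r(r^{-j}\beta)$ defines a morphism $\tau_\beta:X_{U'}\to X_U$ over $F$. Set
$$f_\chi=\sum_\beta c_\beta\;f\circ(\tau_\beta)_*\;:\;J_{U'}\longrightarrow A_F .$$

\begin{lemma}\label{nonzero}
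The homomorphism $f_\chi$ is non-zero.
\end{lemma}

\begin{proof}
Choose an invariant differential on $A_\C$ whose pull-back by $f$ is non-zero, and view this pull-back as an element $\omega$ of $\mathcal S^U$. Let $\Gamma$ act on the vectors of $\mathcal S$ fixed by $n_r(R)$, with $\beta$ acting as $n_r(r^{-j}\beta)$. Write $\omega=\sum_\psi\omega_\psi$ according to the characters $\psi$ of $\Gamma$. The pull-back of our differential by $f_\chi$ is $|\Gamma|\,e\,\omega$, and $e\,\omega$ is the sum of the $\omega_\psi$ over the conjugates $\psi$ of $\chi$. So it suffices to show that $\omega_\chi\neq0$.

The matrices $\delta_r(u,1)$, $u\in R^\times$, fix $\omega$ and permute the primitive characters transitively. Hence it even suffices to show that the sum of the $\omega_\psi$ over all primitive $\psi$ is non-zero. This sum is $\prod_{v\mid r}(1-e_v)\,\omega$, where $e_v$ is the average over $n_v(r^{-1}\Z_r)/n_v(\Z_r)$.

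Apply the factors $1-e_v$ one at a time, and suppose that one of them kills the non-zero vector $\omega'$ obtained so far. Then $\omega'$ is fixed by $n_v(1/r)$. It is also fixed by $\GL_2(O_{F,v})$, because the previous factors involve other primes. By the Cartan decomposition of $n_v(1/r)$, it is fixed by $\delta_v(r,1/r)$. It is then fixed by all upper and all lower unipotent matrices, hence by $\SL_2(F_v)$. This contradicts (A1).
\end{proof}

\subsubsection{The lower bound for the rank}
We apply proposition \ref{criterion} to the curve $X_{U'}$, to $f_\chi$ and to the set $\mathcal B$ of the elements
$$b_u=\delta_r(u,u^{-1})\,n_r(r^{-s})=n_r(u^2r^{-s})\,\delta_r(u,u^{-1})\qquad(u\in R^\times).$$
Conditions (H1) and (H2) hold by construction. The next lemma checks the other two assumptions.

\begin{lemma}\label{count}
On $X_{U'}$, one has $y^+(b_u)\neq y^-(b_u)$ for every $u\in R^\times$, and there are more than $2g_{U'}-2$ distinct points $[z,b_u]$.
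\end{lemma}

\begin{proof}
If $\mu\in O_M^\times$, then $\mu/\overline\mu$ is a root of unity by Kronecker's theorem. The field $M$ embeds in $\Q_\ell$, so it contains at most $\ell-1$ roots of unity.

Suppose that $y^+(b_u)=y^-(b_u)$. Then some $\mu\in M^\times$ satisfies
$$\mu\,n_\fl(1/\ell)\,n_r(u^2r^{-s})\in n_\fl(-1/\ell)\,n_r(u^2r^{-s})\,\widehat\OO^\times .$$
By \eqref{matrix}, $\mu$ is a unit at every prime, and the root of unity $\zeta=\mu/\overline\mu$ is congruent to $1$ modulo a prime above $r$ and to $-1$ modulo a prime above $\ell$. The first congruence forces $\zeta=1$, since $r$ is odd and the completion is $\Q_r$. This contradicts the second one.

Suppose now that $[z,b_u]=[z,b_{u'}]$. In the same way, \eqref{matrix} provides a unit $\mu$ such that $u'^2\equiv\zeta u^2$ mod $r^sR$, where $\zeta$ is the image of $\mu/\overline\mu$ in $R$. The group $(R/r^sR)^\times$ contains at least $r^{(s-1)d}$ squares. So there are at least $r^{(s-1)d}/\ell$ distinct points $[z,b_u]$. By \eqref{s0} and \eqref{genus2},
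$$r^{(s-1)d}/\ell\;\geq\;\bigl(r^{s_0-1}r^{3j}/\ell\bigr)^d\;>\;\bigl(N^5\Delta^{3/2}r^{3j}\bigr)^d\;\geq\;2g_{U'}-2 ,$$
as required.
\end{proof}

By proposition \ref{criterion}, the point $f_\chi(y^+(b_u)-y^-(b_u))$ has infinite order for some $u$. By \eqref{rec}, these points are all conjugate over $M$, so we may take $u=1$. Comparing the definition of $\tau_\beta$ with \eqref{shift} gives
$$f_\chi\bigl(y^+(b_1)-y^-(b_1)\bigr)=\sum_\beta c_\beta\,(\beta\cdot P).$$
Hence $eP\neq0$ in $A(H)\otimes\Q$, and some conjugate of $\chi$ occurs in $A(H)\otimes\C$. As this representation is defined over $\Q$, the character $\chi$ itself occurs. This holds for every primitive $\chi$. By \eqref{j} and \eqref{degree}, we obtain
\begin{equation}\label{rank}
\rk A(H)\geq(r^j-r^{j-1})^d\geq r^{(j-1)d}\geq[H:\Q]^{1/3-\varepsilon}.
\end{equation}

\subsubsection{Removing the ramification}
Set $\mathfrak m=N\ell r^s$. For each prime $v$ of $M_0$ dividing $\mathfrak m$, choose a uniformizer $\varpi_v$. Let $E_v$ be the finite abelian extension of $M_{0,v}$ whose norm group is generated by $\varpi_v$ and by the units congruent to $1$ modulo $\mathfrak m$. By local class field theory, every abelian extension of $M_{0,v}$ of conductor dividing $\mathfrak m$ lies in the maximal unramified extension of $E_v$.

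By Krasner's lemma, there is a finite Galois extension $K/M_0$ which contains $k_0$ and whose completions above $v$ contain $E_v$ for each such $v$. In the situation of the addendum, each $M_{0,v}$ is a field $\Q_q$. Taking $\varpi_v=q$ then gives $E_v\subset\Q_q(\mu_{\mathfrak m})$. As $M_0k_0$ is abelian over $\Q$ in this case, we may take for $K$ any cyclotomic field containing $M_0k_0(\mu_{\mathfrak m})$. In both cases, $K$ does not depend on $k$.

Set $L=HK$. We check that $L/K$ is unramified. At the primes not dividing $\mathfrak m$, both $H/M$ and $M/M_0k_0$ are unramified. At a prime above $v\mid\mathfrak m$, the completion of $M$ is $M_{0,v}$, because $S$ splits completely in $k$. So the completion of $H$ is an abelian extension of $M_{0,v}$ of conductor dividing $\mathfrak m$, and it becomes unramified over the completion of $K$. Finally, $K$ has no real place.

The extension $MK/K$ is a Galois $p$-extension and $L/MK$ is abelian. Thus $L$ is obtained from $K$ by successive unramified abelian extensions, and $L\subset K^{\rm cft}$. By \eqref{rank},
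$$\rk A(L)\geq\rk A(H)\geq[H:\Q]^{1/3-\varepsilon}\geq[L:K]^{1/3-\varepsilon}.$$
As $L$ contains $k$, the degree $[L:K]$ tends to infinity with $[k:\Q]$. This completes the proof of theorem \ref{main} and of its addendum. \qed

\end{document}
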